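\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Open Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbf M}
\newcommand{\Dr}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lambda}
\newcommand{\wla}{\widehat{\lambda}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Text}{T_{\mathrm{ext}}}

\title[A sharp phase transition for the SIRS process]{A sharp phase transition for the SIRS process on regular trees and random regular graphs}
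\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the SIRS process has a single critical infection rate on regular trees and random regular graphs of large degree, however slowly immunity is lost. First, on the $d$-regular tree with $d$ above an absolute constant, the process survives if and only if $\la>\la_c$, and the mean outbreak size diverges like $(\la_c-\la)^{-1}$. Second, the same $\la_c$ governs the random $d$-regular graph. Below it the infection disappears in time $O(\log n)$ from every initial configuration, and above it the infection lasts for time $e^{\Theta(n)}$. Finally, every supercritical Galton--Watson tree of finite mean has a strong survival phase for every deimmunization rate, as Lam and Nguyen predicted. In place of monotonicity, the main proofs use a uniform estimate on the expected effect of one additional infection.
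\end{abstract}

\maketitle

\section{Introduction}

In the SIRS process on a graph $G=(V,E)$, each vertex is susceptible ($S$), infected ($I$) or recovered ($R$). Given an infection rate $\la>0$ and a deimmunization rate $\alpha>0$, the states change as follows:
\begin{itemize}
\item a susceptible vertex becomes infected at rate $\la$ times its number of infected neighbors;
\item an infected vertex recovers at rate $1$;
\item a recovered vertex cannot be infected, and becomes susceptible at rate $\alpha$.
\end{itemize}
We write $S_t,I_t,R_t$ for the three sets of vertices at time $t$. The \emph{survival time} is $\Text=\inf\{t:I_t=\emptyset\}$, and the process \emph{survives} if $\Text=\infty$.

The limit $\alpha=\infty$ is the contact process, whose phase transition is well understood. On regular trees it dies out at and below a critical rate and survives above it, with separate phases of weak and strong survival \cite{Pem,MSZ,Lig96}. Lalley and Su \cite{LS} and Mourrat and Valesin \cite{MV} showed that on random regular graphs the survival time jumps from logarithmic to exponential at the critical rate of the tree. All of this rests on monotonicity. Recent general sharpness theorems also assume that the system is monotone \cite{BDM} or additive \cite{CS}.

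The SIRS process is neither, since an extra infection creates immunity that may block a later one. Known results therefore give sufficient conditions for survival or for extinction. On lattices these go back to \cite{DN,AS,BGS}, and Mountford, Santos, Terra and Vares \cite{MSTV} recently proved complete convergence on $\mathbb Z$ for large $\alpha$. Friedrich, G\"obel, Klodt, Krejca and Pappik \cite{FGKKP} located the threshold asymptotically on expanders whose degree tends to infinity. Long survival on networks with hubs is proved in \cite{HDM,GKK}. Lam and Nguyen \cite{LN} proved exponential survival on sparse random graphs when $\la$ and $\alpha$ are both large, or when the degrees are heavy-tailed.

As is pointed out in \cite{LN,MSTV}, such results leave open whether there is a phase transition in the usual sense, that is, one value of $\la$ that separates extinction from survival. We answer this question for regular trees and random regular graphs of large degree, for all $\alpha$ at once. We also settle the question of \cite{LN} on strong survival. The three results are stated in the next three subsections.

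\subsection{A single critical point on regular trees}
Let $\T_d$ be the tree in which all degrees equal $d$. A configuration is \emph{finite} if all but finitely many vertices are susceptible. For the process started from one infected vertex, with all others susceptible, let $\chi=\E\int_0^\infty|I_t|\,dt$. This is also the expected total number of infections.

\begin{theorem}\label{thm:tree}
There is an absolute constant $d_0$ such that for every $d\ge d_0$ and every $\alpha>0$ there exists $\la_c=\la_c(d,\alpha)\in[\frac1d,\frac1{d-2}]$ with the following properties. Consider the SIRS process on $\T_d$, started from any finite configuration with at least one infected vertex.
\begin{enumerate}[(i)]
\item If $\la\le\la_c$, the process dies out almost surely.
\item If $\la>\la_c$, the process survives with positive probability.
\end{enumerate}
Moreover, uniformly in $\alpha>0$ and $\la<\la_c$,
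\begin{equation}\label{eq:chi}
\chi=\frac{1+O(d^{-1/2})}{d\,(\la_c-\la)}.
\end{equation}
\end{theorem}

Extinction for $\la<1/d$ follows from a first moment bound, and survival from one vertex for $\la>1/(d-2)$ follows by tracking first infections only. Between these values the outcome depends on reinfections. The theorem says that it changes there exactly once, and that the critical process dies out.

\subsection{The same threshold on random regular graphs}
Even given Theorem \ref{thm:tree}, a non-monotone epidemic could be bistable: a large outbreak might sustain itself at a rate for which a single infection cannot spread. Our second theorem excludes this at every $\la<\la_c$. Let $G_n$ be a uniformly random simple $d$-regular graph on $n$ vertices.

\begin{theorem}\label{thm:graph}
Fix $d\ge d_0$, $\alpha>0$ and $\la\ne\la_c(d,\alpha)$. There are constants $c_1,c_2>0$ such that w.h.p.\ $G_n$ has the following property.
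\begin{enumerate}[(i)]
\item If $\la<\la_c$, then $\E|I_t|\le c_2|I_0|e^{-c_1t}$ for every initial configuration and every $t\ge0$.
\item If $\la>\la_c$, then from every configuration with $k\ge1$ infected vertices,
\[
\P\big(e^{c_1n}\le\Text\le e^{c_2n}\big)\ge\vartheta_k-o(1).
\]
Here $o(1)$ is uniform in the configuration, the numbers $\vartheta_k>0$ do not depend on $n$, and $\vartheta_k\to1$ as $k\to\infty$.
\end{enumerate}
In particular, when all vertices are initially infected, the survival time is w.h.p.\ $\Theta(\log n)$ for $\la<\la_c$ and $e^{\Theta(n)}$ for $\la>\la_c$.
\end{theorem}

This is the SIRS counterpart of the theorem of \cite{LS,MV}. The proof uses only the two deterministic properties of $G_n$ listed in Lemma \ref{lm:rrg}, one for each part.

\subsection{Strong survival for every deimmunization rate}
The process \emph{survives strongly} if the root is infected at arbitrarily large times. For Galton--Watson trees with offspring mean $m$, Lam and Nguyen \cite[Theorem 1.3]{LN} proved strong survival for large $\la$ when $\alpha>1/(\sqrt m-1)$ and the offspring law is unbounded and satisfies a tail condition. They expected a strong survival phase to exist for every $\alpha>0$. We confirm this, with no condition on the tail or on the size of the degrees.

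\begin{theorem}\label{thm:strong}
Consider a Galton--Watson tree with offspring mean $m\in(1,\infty)$, with the root infected and all other vertices susceptible. If $\la>1/(\sqrt m-1)$, then for every $\alpha>0$ the SIRS process survives strongly with positive probability.
\end{theorem}

\begin{corollary}\label{cor:three}
Let $d\ge d_0$ and $\alpha>0$. The process on $\T_d$ started from the root dies out for $\la\le\la_c$. It survives with positive probability, but almost surely not strongly, for $\la_c<\la<1/(2\sqrt d)$. It survives strongly with positive probability for $\la>1/(\sqrt{d-1}-1)$.
\end{corollary}

We have not tried to optimize $d_0$, and our method leaves the following open.

\begin{question}
Do Theorems \ref{thm:tree} and \ref{thm:graph} hold for all $d\ge3$? Is the set of $\la$ for which the process survives strongly an interval?
\end{question}

\subsection{Organization}
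Section \ref{sec:prelim} collects preliminaries, and Section \ref{sec:value} proves the main estimate. Section \ref{sec:critical} constructs $\la_c$ and proves Theorem \ref{thm:tree}(i) and \eqref{eq:chi}. Section \ref{sec:super} proves part (ii) of both theorems, and Section \ref{sec:sub} proves Theorem \ref{thm:graph}(i). Section \ref{sec:strong}, on strong survival, can be read directly after Section \ref{sec:prelim}.

\subsection{High-level proof sketch and our contribution}
Define the \emph{value} of infecting a susceptible vertex $x$ as the resulting change in the expected total infected time. We do not show that the value is positive. We show that it equals the value of an isolated infection, up to a relative error $O(W(x))$, where $W(x)$ is a weighted count of the non-susceptible vertices near $x$ (Proposition \ref{prop:value}). The estimate holds for every configuration, every time horizon and every $\alpha$. It comes from two inequalities that bound each other, and the factor $d^{-1/2}$ closes the loop.

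The average of $W$ over infection attempts is small, so raising $\la$ helps on average. This yields an approximate resolvent identity for $\chi$, from which the uniqueness of $\la_c$ follows. The identity plays the part of the differential inequality that Aizenman and Newman \cite{AN} derived from the triangle condition in percolation; see \cite{Wu,Sch} for the contact process on trees and highly nonamenable graphs.

Above $\la_c$ we show that the infection grows exponentially in any branch of the tree, whatever immunity the branch starts with and whatever happens outside it. A small subset of $G_n$ has many disjoint branches attached to it. This geometric idea comes from \cite{LS,MV}.

Below $\la_c$ we lift the process to the universal cover. For the contact process this gives a domination, but here it does not: the lifted process has some infections suppressed, and suppressing an infection of negative value helps the epidemic. We prove that such gains are outweighed by the losses from suppressing typical infections. This comparison is exact enough to reach $\la_c$.

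For Theorem \ref{thm:strong} we follow Pemantle's plan \cite{Pem} of sending the infection down the tree and back. As in the forced infections of \cite{LN}, we use deimmunization marks to guarantee that an arrow is effective. The new step is to place these marks along a slowly moving front, which makes the exponential cost of the return trip independent of $\alpha$.

\subsection{Notation}
\begin{itemize}
\item We put $\beta=\la d$, $q=d^{-1/2}$ and $\wla=\la/(1+\la)$. Graph distance is $|x-y|$.
\item $Pf(x)=\frac1d\sum_{y\sim x}f(y)$ and $\ip fg=\sum_xf(x)g(x)$. Kernels act as operators, inequalities between kernels are entrywise, and products of functions are pointwise.
\item A vertex is \emph{occupied} if it is infected or recovered. The configurations $\eta^{x,I}$ and $\eta^{x,R}$ are obtained from $\eta$ by setting the state of $x$ to $I$ and to $R$.
\item $C$, $C_1$ and the constants in $O(\cdot)$ within proofs are absolute, and $C$ may change from line to line. The constants $c,c_1,c_2$ may depend on $d,\la,\alpha$.
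\item In Sections \ref{sec:value}--\ref{sec:sub} we assume $d\ge d_0$, where $d_0$ is chosen so that finitely many inequalities of the form $Cq\le1$ hold.
\item W.h.p.\ means with probability tending to $1$ as $n\to\infty$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Random graphs}
We use two standard facts, from \cite[Lemma 2.1]{LuS} and \cite[Theorem 4.16]{HLW} respectively.

\begin{lemma}\label{lm:rrg}
Fix $d\ge3$.
\begin{enumerate}[(i)]
\item For each fixed $\ell$, w.h.p.\ every ball of radius $\ell$ in $G_n$ contains at most one cycle.
\item For each $\delta>0$ there is $\ep>0$ such that w.h.p.\ every set $B$ of at most $\ep n$ vertices spans at most $(1+\delta)|B|$ edges.
\end{enumerate}
\end{lemma}

\subsection{Graphical representation}
Each vertex carries Poisson clocks of rates $1$ and $\alpha$, whose points are \emph{recovery marks} and \emph{deimmunization marks}. Each directed edge carries a Poisson clock of rate $\la$, whose points are \emph{arrows}. The clocks are independent, and each point triggers the corresponding transition if the current states allow it.

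An \emph{arrow path} of length $j$ is a walk of $j$ steps together with an arrow on each step, at increasing times. Suppose that all degrees are at most $d$. Then, for any vertex $x$,
\begin{equation}\label{eq:paths}
\E\,\#\{\text{arrow paths of length $j$ in $[0,T]$ starting at $x$}\}\le(\beta T)^j/j!,
\end{equation}
and the same bound holds for paths ending at $x$. Infection spreads only along arrow paths, and so does any difference between two processes driven by the same clocks. Since each infected vertex transmits at rate at most $\beta$, we also have
\begin{equation}\label{eq:first}
\E|I_t|\le e^{(\beta-1)t}|I_0|.
\end{equation}

\subsection{Probabilistic tools}
We write $\Dr X$ for the drift of an adapted jump process $X$, so that $X_t-\int_0^t\Dr X_s\,ds$ is a martingale. We put $\M[X]=\E\int_0^\infty X_t\,dt$. If $X,Z,Z'\ge0$, then
\begin{equation}\label{eq:lyap}
\Dr X\le Z'-Z\quad\Longrightarrow\quad\M[Z]\le X_0+\M[Z'].
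\end{equation}
The drift of a product is $\Dr(XX')=X\Dr X'+X'\Dr X+\Gamma$, where $\Gamma$ is the sum over all possible transitions of the rate times $\Delta X\,\Delta X'$.

\begin{definition}
A \emph{perturbed process} $(\eta_t)$ is an adapted process of finite configurations on $\T_d$ that changes one vertex at a time, as follows. Recovery and deimmunization occur at rates $1$ and $\alpha$. A susceptible vertex $z$ becomes infected at rate $\beta P\one_{I_t}(z)+r_t(z)\ge0$, and jumps directly to the recovered state at rate $r'_t(z)\ge0$. The process is \emph{thinned} if $r_t+r_t'\le0$.
\end{definition}

The SIRS process is the case $r=r'=0$. We will always have $\sum_z(r_t(z)+r'_t(z))_+\le\beta$. By comparison with a linear birth process, the number of jumps in a bounded time interval then has all moments. Our functionals are bounded by polynomials in this number, which justifies the drift computations.

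For the SIRS process on $\T_d$ started from a finite $\eta$, and for $x$ susceptible in $\eta$, define
\[
h_t(\eta)=\E^\eta\int_0^t|I_s|\,ds,\qquad u_t(\eta,x)=h_t(\eta^{x,I})-h_t(\eta),\qquad u'_t(\eta,x)=h_t(\eta^{x,R})-h_t(\eta).
\]
Let $\chi_t$ be the value of $h_t$ when one vertex is infected and all others are susceptible. It increases to $\chi$, and $\chi_t\ge1-e^{-t}$.

\begin{lemma}\label{lm:dynkin}
For a perturbed process and $T<\infty$,
\[
\E\int_0^T|I_t|\,dt=h_T(\eta_0)+\E\int_0^T\sum_{z\in S_t}\big(r_t(z)\,u_{T-t}(\eta_t,z)+r'_t(z)\,u'_{T-t}(\eta_t,z)\big)\,dt.
\]
\end{lemma}

\begin{proof}
By the backward equation, the drift of $h_{T-t}(\eta_t)$ is $-|I_t|$ plus the displayed sum over $z$. This process vanishes at $t=T$.
\end{proof}

Finally, we recall McDiarmid's inequality \cite{McD}. If $X$ is a function of $N$ independent variables and changing one of them changes $X$ by at most $D$, then $\P(X\le\E X-s)\le\exp(-2s^2/(ND^2))$.

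\section{The value of an infection}\label{sec:value}

Throughout this section $\beta\le2$.

\subsection{Crowding}
Define symmetric kernels on $\T_d$ by
\[
K(x,y)=q^{|x-y|},\qquad K'(x,y)=(2q)^{|x-y|},\qquad
J(x,y)=\begin{cases}(100/d)^{|x-y|},&x\ne y,\\ q,&x=y.\end{cases}
\]
They depend only on distance, so they commute with $P$. A vertex $x\ne y$ has one neighbor closer to $y$ and $d-1$ neighbors farther from it. For large $d$ this gives
\begin{equation}\label{eq:kernels}
PK\le2qK,\qquad PK'\le4qK',\qquad PJ\le J/50,\qquad P\le J.
\end{equation}
Also $P^j(y,z)=d^{-j}$ when $|y-z|=j$. Hence, if $f\ge0$ satisfies $Pf\le\kappa f$, and $\zeta>0$ satisfies $\zeta\kappa\le4q$, then
\begin{equation}\label{eq:J}
\sum_zJ(y,z)\,\zeta^{|y-z|}f(z)\le qf(y)+\sum_{j\ge1}(100\zeta)^jP^jf(y)\le Cq\,f(y).
\end{equation}

The \emph{crowding} of a configuration $\eta$ at $x$ is $W_\eta(x)=\sum_{y\text{ occupied}}K(x,y)$. For a perturbed process, let $A_t$ be the set of vertices that have been occupied at some time in $[0,t]$. Omitting the time index, put
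\[
W=K\one_A,\qquad U=W+K\one_I,\qquad Y=W\cdot J\one_I,\qquad\Pi_\omega=\sum_{a\in I}\omega(a)\,(W(a)-1).
\]
Here $\omega$ is a fixed positive function, and we write $\Pi$ when $\omega\equiv1$. Note that $W\ge W_{\eta_t}$, that $W\ge1$ on $A$, and that $PW\le2qW$. We define $W'$ and $\Pi'_\omega$ in the same way, using $K'$.

\begin{lemma}\label{lm:drift}
Every thinned process satisfies the following.
\begin{enumerate}[(i)]
\item $\Dr W\le4qK\one_I\le4qW$ and $\Dr U\le-\frac12K\one_I$.
\item If $\omega(x)\le2\omega(y)$ whenever $x\sim y$, then $\Dr\Pi_\omega\le-\frac12\Pi_\omega+Cq\ip\omega{\one_I}$. The same holds for $\Pi_\omega'$.
\item If $F\ge0$ is bounded and $PF\le2F$, then $\ip F{\Dr Y}\le-\frac78\ip FY+Cq\ip F{\one_I}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A vertex $y$ becomes occupied at rate at most $\beta P\one_I(y)$. So $\Dr W\le\beta KP\one_I\le4qK\one_I$ and $\Dr(K\one_I)\le(4q-1)K\one_I$, which gives (i).

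For (ii), recoveries contribute $-\Pi_\omega$. A new infection at $y$ adds a term of size at most $\omega(y)W(y)$, and the total rate of this gain is at most $\beta\ip{P(\omega W)}{\one_I}\le8q\ip{\omega W}{\one_I}$. By (i), the existing terms grow at total rate at most $4q\ip{\omega W}{\one_I}$. Since $\ip{\omega W}{\one_I}=\Pi_\omega+\ip\omega{\one_I}$, the claim follows. For $K'$, replace $q$ by $2q$.

For (iii), \eqref{eq:kernels} gives $\Dr(J\one_I)\le(\frac1{25}-1)J\one_I$. The two factors of $Y$ jump together only at infections. Hence
\[
\Dr Y(z)\le\big(4q+\tfrac1{25}-1\big)Y(z)+\sum_y\beta P\one_I(y)\,K(y,z)J(y,z).
\]
Multiply by $F(z)$ and sum over $z$. By \eqref{eq:J} with $\zeta=q$, the last term contributes at most $Cq\ip F{P\one_I}\le Cq\ip F{\one_I}$.
\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{prop:value}
For all $\alpha>0$, $t>0$, finite $\eta$, and $x$ susceptible in $\eta$,
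\[
|u_t(\eta,x)-\chi_t|\le C\chi_tW_\eta(x),\qquad|u'_t(\eta,x)|\le C\chi_t\,(1+W_\eta(x)).
\]
\end{proposition}

Fix $t$. Let $\Theta$ be the supremum of
\[
\frac{|h_s(\xi')-h_s(\xi)|}{1+W_\xi(x)}
\]
over $s\le t$, vertices $x$, and finite configurations $\xi,\xi'$ that agree off $x$. By \eqref{eq:paths}, $\Theta\le te^{2t}<\infty$. The proposition follows from two lemmas.

\begin{lemma}\label{lm:colors}
For $s\le t$, we have $|u_s(\eta,x)-\chi_s|\le C\Theta\,W_\eta(x)$.
\end{lemma}

\begin{proof}
Run the SIRS process from $\eta^{x,I}$. Color $x$ red and the occupied vertices of $\eta$ blue. A newly infected vertex takes the color of the vertex that infected it, and keeps that color until it becomes susceptible. A red recovered vertex is \emph{hidden} until it receives an arrow from a blue infected vertex. It is then \emph{exposed} until it becomes susceptible.

The \emph{red configuration} shows the red vertices in their true states and all other vertices as susceptible. The \emph{blue configuration} shows the blue and the exposed vertices in their true states and all others as susceptible. We mark the corresponding quantities by superscripts $\mathrm r$ and $\mathrm b$, and put $\nu=\beta P\one_{I^{\mathrm b}}$. Both configurations are thinned processes.
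\begin{itemize}
\item The red one has $r=-\beta P\one_{I^{\mathrm r}}$ on the blue vertices.
\item The blue one has $r=-\nu$ on $I^{\mathrm r}$, and $r=-\nu$, $r'=\nu$ on the hidden vertices.
\end{itemize}
There are no other perturbations. Apply Lemma \ref{lm:dynkin} to both and add. Since $|I|=|I^{\mathrm r}|+|I^{\mathrm b}|$,
\begin{equation}\label{eq:three}
|h_s(\eta^{x,I})-h_s(\eta)-\chi_s|\le\Theta\,\M[Z_1+Z_2+2Z_3],
\end{equation}
where
\[
Z_1=\beta\ip{\one_{\mathrm{blue}}(1+W^{\mathrm r})}{P\one_{I^{\mathrm r}}},\qquad
Z_2=\ip{\nu(1+W^{\mathrm b})}{\one_{I^{\mathrm r}}},\qquad
Z_3=\sum_{z\text{ hidden}}\nu(z)(1+W^{\mathrm b}(z)).
\]

Put $\Phi=\ip{W^{\mathrm b}}{\one_{I^{\mathrm r}}}$ and $\Psi=\ip{W^{\mathrm b}}{Y^{\mathrm r}}$. A jump of $W^{\mathrm b}$ never changes the red configuration, so the product rule has no cross terms. Lemma \ref{lm:drift} gives
\[
\Dr\Phi\le(8q-1)\Phi,\qquad\Dr\Psi\le(4q-\tfrac78)\Psi+Cq\,\Phi.
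\]
Initially $\Phi_0=W_\eta(x)$, and $\Psi_0\le CqW_\eta(x)$ by \eqref{eq:J}. By \eqref{eq:lyap}, $\M[\Phi+\Psi]\le CW_\eta(x)$.

Since $\one_{\mathrm{blue}}\le W^{\mathrm b}$ and $P\le J$, we have $Z_1\le2\Phi+2\Psi$. Since $\nu\le\min(2,\frac12K\one_{I^{\mathrm b}})$, we have $Z_2\le3\Phi$.

For $Z_3$, consider $X=\sum_{z\text{ hidden}}U^{\mathrm b}(z)$, which starts at $0$. Red recoveries add terms at total rate at most $2\Phi$, because $U^{\mathrm b}\le2W^{\mathrm b}$. Each existing term has drift at most $-\frac12K\one_{I^{\mathrm b}}(z)\le-\nu(z)$, and is removed by exposure at rate $\nu(z)$. Deimmunization only decreases $X$. Thus $\Dr X\le2\Phi-Z_3$, and so $\M[Z_3]\le2\M[\Phi]$. Inserting the three bounds in \eqref{eq:three} completes the proof.
\end{proof}

\begin{lemma}\label{lm:ghost}
We have $\Theta\le C\chi_t+Cq\Theta$.
\end{lemma}

\begin{proof}
Let $\xi,\xi'$ agree off $x$, and let $(\xi_v)_{v\ge0}$ be the SIRS process from $\xi$. Keep a second state at $x$, started at $\xi'(x)$. It responds to the marks at $x$ and to arrows from the infected neighbors of $x$ in $\xi_v$, but it affects no other vertex. Let $\xi'_v$ be $\xi_v$ with the state of $x$ replaced by the second state. Let $\sigma_v$ be $1$ if exactly one of the two states at $x$ is $I$, and $0$ otherwise.

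Then $(\xi'_v)$ is a perturbed process with $r'=0$, with $|r|\le\la\sigma$ on the neighbors of $x$, and with $r=0$ elsewhere. Define $U^\circ$ as $U(x)$ for the process $(\xi_v)$, with the contribution of $x$ itself left out. Then $PW_{\xi'_v}(x)\le2q(1+U^\circ_v)$. Lemmas \ref{lm:dynkin} and \ref{lm:colors} give, for $s\le t$,
\begin{equation}\label{eq:ghost}
|h_s(\xi')-h_s(\xi)|\le\E\int_0^t\sigma_v\big(1+2\chi_t+Cq\Theta(1+U_v^\circ)\big)\,dv.
\end{equation}

Define a function $\phi$ of the unordered pair of states at $x$. It is $0$ if the states agree, and
\[
\phi(IR)=2,\qquad\phi(SR)=\frac4{2+\alpha},\qquad\phi(IS)=1+\frac4{2+\alpha}.
\]
Let $f\le2$ be the current rate of arrows into $x$ from infected neighbors. The drift of $\phi$ is
\begin{align*}
&-2+\alpha\,\tfrac{2-\alpha}{2+\alpha}\le-1&&\text{in state }IR,\\
&-1-f\,\phi(IS)\le-1&&\text{in state }IS,\\
&\tfrac{(2f-4)\alpha}{2+\alpha}\le0&&\text{in state }SR.
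\end{align*}
States that agree remain equal. So $\Dr\phi\le-\sigma$ and $\phi\le3$, whatever the value of $\alpha$. It follows that $\E\int_0^t\sigma_v\,dv\le\min(t,3)\le4\chi_t$.

As in Lemma \ref{lm:drift}(i), $\Dr U^\circ\le8q\one_{\{\xi_v(x)=I\}}$. The processes $\phi$ and $U^\circ$ never jump together, and $\phi\one_{\{\xi_v(x)=I\}}\le3\sigma$. Therefore
\[
\Dr\big(\phi(1+U^\circ)\big)\le-\sigma(1+U^\circ)+24q\sigma\le-\tfrac12\sigma(1+U^\circ).
\]
This gives $\M[\sigma(1+U^\circ)]\le6(1+2W_\xi(x))$. So the right side of \eqref{eq:ghost} is at most $10\chi_t+Cq\Theta(1+W_\xi(x))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:value}]
Since $\Theta$ is finite, Lemma \ref{lm:ghost} gives $\Theta\le C\chi_t$. This is the bound on $u'_t$, and Lemma \ref{lm:colors} gives the bound on $u_t$.
\end{proof}

A configuration with no infected vertex has $h_t=0$. Adding the infected vertices of $\eta$ one at a time, we obtain the following.

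\begin{corollary}\label{cor:h}
If $\eta$ is finite with infected set $I$, then $\big|h_t(\eta)-\chi_t|I|\big|\le C\chi_t\sum_{a\in I}(W_\eta(a)-1)$.
\end{corollary}

\section{The critical point on regular trees}\label{sec:critical}

In this section we display the dependence on $\beta$. We write $i_\beta(t)=\E|I_t|$ for the process started from one infected vertex, and $\widehat\chi(\beta,\kappa)=\int_0^\infty e^{-\kappa t}i_\beta(t)\,dt$.

\subsection{An approximate resolvent identity}
For this process $\Pi_0=0$. So for $\beta\le2$, Lemma \ref{lm:drift}(ii) gives $\E\Pi_t\le Cq\int_0^te^{-(t-s)/2}i_\beta(s)\,ds$. Hence, for every nonincreasing $w\ge0$,
\begin{equation}\label{eq:triangle}
\int_0^Tw(t)\,\E\Pi_t\,dt\le Cq\int_0^Tw(t)\,i_\beta(t)\,dt.
\end{equation}

\begin{lemma}\label{lm:resolvent}
For $0<\beta<\beta'\le2$ and $T<\infty$,
\[
\chi_T(\beta')-\chi_T(\beta)=(1+O(q))\,(\beta'-\beta)\int_0^Ti_{\beta'}(t)\,\chi_{T-t}(\beta)\,dt.
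\]
In particular, $\chi_T$ is continuous and increasing on $(0,2]$.
\end{lemma}

\begin{proof}
The process with parameter $\beta'$ is a perturbation of the one with parameter $\beta$, with $r=(\beta'-\beta)P\one_I$. By Lemma \ref{lm:dynkin}, the left side equals
\[
(\beta'-\beta)\,\E\int_0^T\ip{\one_Su_{T-t}}{P\one_I}\,dt,
\]
where $u$ is computed with parameter $\beta$. Since $W\ge1$ off $S$, Proposition \ref{prop:value} gives
\[
|\one_Su_{T-t}-\chi_{T-t}(\beta)|\le C\chi_{T-t}(\beta)\,W
\]
at every vertex. Now $\ip1{P\one_I}=|I|$ and $\ip W{P\one_I}\le2q(|I|+\Pi)$. Apply \eqref{eq:triangle} with parameter $\beta'$ and $w(t)=\chi_{T-t}(\beta)$.
\end{proof}

Define
\[
\beta_c=\sup\{\beta\le2:\chi(\beta)<\infty\},\qquad\la_c=\beta_c/d.
\]
By \eqref{eq:first}, $\beta_c\ge1$. When a vertex is first infected, it sends an arrow to a given child before recovering with probability $\wla$. So a vertex at distance $j$ from the root is eventually infected with probability at least $\wla^j$. Thus $\chi=\infty$ if $(d-1)\wla>1$, which gives $\la_c\le1/(d-2)$. In particular $\beta_c\le9/8$. By Lemma \ref{lm:resolvent}, $\chi$ is finite on $(0,\beta_c)$ and infinite on $(\beta_c,2]$.

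\begin{lemma}\label{lm:laplace}
Formula \eqref{eq:chi} holds. If $\beta_c<\beta'\le2$, then $\widehat\chi(\beta',\kappa)=\infty$ for some $\kappa\in(0,1]$.
\end{lemma}

\begin{proof}
Multiply the identity in Lemma \ref{lm:resolvent} by $\kappa e^{-\kappa T}$ and integrate over $T$. This gives
\[
\widehat\chi(\beta',\kappa)\ge(1-Cq)(\beta'-\beta)\,\widehat\chi(\beta',\kappa)\,\widehat\chi(\beta,\kappa).
\]
Hence
\begin{equation}\label{eq:dichotomy}
\widehat\chi(\beta',\kappa)<\infty\quad\Longrightarrow\quad\widehat\chi(\beta,\kappa)\le\frac{1+Cq}{\beta'-\beta}.
\end{equation}
If $\beta'>\beta_c$, choose $\beta\in(\beta_c,\beta')$. Then $\widehat\chi(\beta,\kappa)\to\infty$ as $\kappa\downarrow0$, and the second claim follows.

Now let $\beta<\beta_c$. Letting $\kappa\downarrow0$ and then $\beta'\uparrow\beta_c$ in \eqref{eq:dichotomy} gives the upper bound in \eqref{eq:chi}. For $\beta'\in(\beta_c,2]$, Lemma \ref{lm:resolvent} gives
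\[
\chi_T(\beta')\le\chi(\beta)+(1+Cq)(\beta'-\beta)\chi(\beta)\chi_T(\beta').
\]
Since $\chi_T(\beta')\to\infty$, we must have $(1+Cq)(\beta'-\beta)\chi(\beta)\ge1$. Letting $\beta'\downarrow\beta_c$ gives the lower bound.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tree}(i)}
Let $\beta<\beta_c$ and start from one infected vertex. By the Markov property, $\E h_\infty(\eta_t)=\chi-\chi_t\le\chi$. Corollary \ref{cor:h} and \eqref{eq:triangle} give
\[
T\chi\ge\int_0^T\E h_\infty(\eta_t)\,dt\ge\chi\int_0^T\big(i_\beta(t)-C\,\E\Pi_t\big)\,dt\ge\tfrac12\chi\,\chi_T.
\]
So $\chi_T\le2T$ for all $T$. By continuity this also holds at $\beta=\beta_c$.

Now let $\beta\le\beta_c$ and start from any finite $\eta$. By Corollary \ref{cor:h}, $h_T(\eta)/T$ is bounded in $T$, so $\liminf_t\E|I_t|<\infty$. From any configuration with at most $j$ infected vertices, the process dies out with probability at least $(1+\beta)^{-j}$. By L\'evy's zero--one law, $|I_t|\to\infty$ almost surely on the event of survival. Fatou's lemma shows that this event has probability zero. \qed

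\section{Survival above the critical point}\label{sec:super}

In this section $\la>\la_c$ is arbitrary, and we no longer assume $\beta\le2$.

\subsection{Growth in a branch}
A \emph{branch} at a directed edge $(a,v)$ of a graph is the component $\mathcal B$ of $v$ after deleting that edge, provided that $\mathcal B$ does not contain $a$ and is a tree, rooted at $v$, in which every vertex has $d-1$ children.

\begin{lemma}\label{lm:branch}
There is $c>0$ with the following property. Let $\mathcal B$ be a branch at $(a,v)$ in a graph with degrees at most $d$. Start from any finite configuration in which $a$ is infected and no vertex of $\mathcal B$ is infected. Then
\[
\E\int_0^T|I_t\cap\mathcal B|\,dt\ge ce^{cT}\qquad\text{for all }T\ge1/c.
\]
\end{lemma}

\begin{proof}
We will choose $N\ge1$ and $\theta\in(0,1)$ depending only on $d,\la,\alpha$. Let $\mathcal B_0\subset\mathcal B$ be a downward path of $N$ vertices starting at $v$, and define $s$ by $e^{-\alpha s}=\theta$. Let $\mathcal E$ be the following event.
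\begin{itemize}
\item During $[0,s]$ there is no recovery mark on $\mathcal B_0\cup\{a\}$, and no arrow from $\mathcal B_0$ to $\mathcal B\setminus\mathcal B_0$.
\item Each vertex of $\mathcal B_0$ has a deimmunization mark in $[0,s/2]$.
\item During $[s/2,s]$ an arrow path runs from $a$ through all of $\mathcal B_0$.
\end{itemize}
The probability of $\mathcal E$ is positive and depends only on $d,\la,\alpha,N,s$. We condition on $\mathcal E$ and call time $s$ the new time $0$. At this time $\mathcal B_0$ is infected.

Say that a vertex of $\mathcal B\setminus\mathcal B_0$ is \emph{hit} when it first receives an arrow from an infected neighbor. No vertex has been hit yet. The state of a vertex has no effect before it is hit, and we leave that state out of the filtration until then. When a vertex is hit, it is still immune with conditional probability at most $\theta$.

\smallskip
\emph{Case 1: $\la>1/(d-2)$.} An infected vertex sends an arrow along a given edge within time $\tau$, and before recovering, with probability
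\begin{equation}\label{eq:ptau}
p(\tau)=\wla\big(1-e^{-(1+\la)\tau}\big).
\end{equation}
Take $N=1$, and choose $\theta$ and $\tau$ with $(d-1)(1-\theta)p(\tau)>1$. Apply the strong Markov property at the first infection of each ancestor. We find that a vertex at depth $j$ in $\mathcal B$ is infected by time $j\tau$ with probability at least $((1-\theta)p(\tau))^j$. It then stays infected for a unit of time with probability $e^{-1}$. Summing over the $(d-1)^j$ vertices at depth $j$ proves the claim.

\smallskip
\emph{Case 2: $\la_c<\la\le1/(d-2)$.} Now $\beta\le2$. Take $\kappa$ from Lemma \ref{lm:laplace}, and choose $T_1$ with $H:=\int_0^{T_1}e^{-\kappa t}i_\beta(t)\,dt\ge8/\kappa$. For finite configurations on $\T_d$, define
\[
f(\eta)=\frac1H\int_0^{T_1}e^{-\kappa t}\,\E^\eta|I_t|\,dt=\frac1H\Big(e^{-\kappa T_1}h_{T_1}(\eta)+\kappa\int_0^{T_1}e^{-\kappa t}h_t(\eta)\,dt\Big).
\]
The first expression shows that $f\le c_1|I|$, and that under the SIRS dynamics the drift of $f$ is at least $\kappa f-|I|/H$. The second shows, by Proposition \ref{prop:value} and Corollary \ref{cor:h}, that occupying a vertex $z$ changes $f$ by at most $C(1+W(z))$, and that $f\ge|I|-C_1\Pi$.

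Embed $\mathcal B\cup\{a\}$ in $\T_d$. Let $\eta_t$ show the true states of $\mathcal B_0$ and of the vertices already hit, and show all other vertices as susceptible. Its infected set is the true infected set in $\mathcal B$. It is a perturbed process with three perturbations:
\begin{itemize}
\item at vertices of $\mathcal B\setminus\mathcal B_0$ not yet hit, $0\le r'=-r\le\theta\beta P\one_I$;
\item at $a$, $-\la\le r\le0$;
\item at $v$, $0\le r\le\la$.
\end{itemize}
Since $W(v)\ge1$ and $\la W(a)\le\la W(v)/q\le W(v)$,
\[
\Dr f\ge\kappa f-|I|/H-C\theta(|I|+\Pi)-CW(v).
\]
The process is thinned apart from the extra infections of $v$, and these do not change $W$. So Lemma \ref{lm:drift} gives
\[
\Dr\Pi\le-\tfrac12\Pi+Cq|I|+W(v),\qquad\Dr U(v)\le1.
\]
In particular $\E W_t(v)\le4+t$.

Let $V=f-(C_1+1)\kappa\Pi$. Using $\kappa f\ge\frac\kappa2V+\frac\kappa2(|I|-C_1\Pi)$, we obtain
\[
\Dr V\ge\frac\kappa2V+\Big(\frac\kappa2-\frac1H-C\theta-Cq\kappa\Big)|I|+\Big(\frac\kappa2-C\theta\Big)\Pi-CW(v).
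\]
Choose $\theta$ so small that both brackets are nonnegative. Since $\mathcal B_0$ is a path, $\Pi_0\le3qN$, and so $V_0\ge N/2$. Therefore
\[
e^{-\kappa t/2}\,\E V_t\ge\frac N2-C\int_0^\infty e^{-\kappa y/2}(4+y)\,dy\ge1
\]
once $N$ is large. As $V\le c_1|I|$, the expected number of infected vertices in $\mathcal B$ grows exponentially.
\end{proof}

\subsection{Doubling the infected set}

\begin{lemma}\label{lm:double}
There are $c,\ep>0$ such that the following holds on $\T_d$ for all $k\ge1$, and w.h.p.\ on $G_n$ for all $1\le k\le\ep n$. For every finite configuration with $k$ infected vertices there is a time $t\ge1/\beta$ such that
\[
\P(|I_t|\ge2k)\ge1-e^{-ck}.
\]
\end{lemma}

\begin{proof}
Choose $T$ so that the bound of Lemma \ref{lm:branch} applies and is at least $6T$. Choose $L\geq1$ with $\sum_{j>L}(\beta T)^j/j!\le\frac12$. Let $B$ be the set of vertices within distance $L$ of $I_0$, so that $|B|\le d^{L+1}k$. By Lemma \ref{lm:rrg}(ii) with $\delta=d^{-L-1}$, we may assume for small $\ep$ that $B$ spans at most $|B|+k$ edges. On $\T_d$ this is automatic.

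Take a breadth-first spanning forest of $B$ rooted at $I_0$. It has $|B|-k$ edges, so $B$ spans at most $2k$ further edges. Call a directed edge $(a,v)$ with $a\in I_0$ \emph{good} if it belongs to the forest and no vertex of the subtree below it, including $v$, meets one of these further edges. Each further edge spoils at most two of the $dk$ candidates. Hence at least $(d-4)k\ge k$ candidates are good. Below each good edge hangs a complete $(d-1)$-ary tree that reaches distance $L$ from $I_0$, and these trees are disjoint.

Let $G'$ be the subgraph induced on $B$, with each of these trees extended to an infinite branch by new susceptible vertices. By Lemma \ref{lm:branch}, there is $t\le T$ at which the process on $G'$ has at least $6k$ infected vertices in expectation. By \eqref{eq:first}, $t\ge1/\beta$.

Compare the processes on the original graph and on $G'$ with the process on the subgraph induced on $B$, using the same clocks there. In each comparison, a vertex can be infected in just one of the two processes only if it is the end of an arrow path from $I_0$ that leaves $B$. Such a path has length greater than $L$. By \eqref{eq:paths}, the process on the original graph satisfies $\E|I_t\cap B|\ge5k$.

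Choose $L'$ with $d^{L+1}(\beta T)^{L'}/L'!\le1$. Let $X$ count the vertices of $I_t\cap B$ at which no arrow path of length $L'$ ends during $[0,T]$. Then $\E X\ge4k$. Group the clocks by vertex, assigning each arrow to its target. Whether $x$ is counted depends only on the groups within distance $L'$ of $x$. So $X$ depends on at most $d^{L+L'+2}k$ independent groups, and each of them affects $X$ by at most $d^{L'+1}$. McDiarmid's inequality gives $\P(X<2k)\le e^{-ck}$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:tree}(ii) and \ref{thm:graph}(ii)}
Put $\vartheta_k=\prod_{j\ge0}(1-e^{-c2^jk})$. These numbers are positive and tend to $1$. On $\T_d$, repeated use of Lemma \ref{lm:double} shows that the process survives with probability at least $\vartheta_k$.

On $G_n$, let $k_*=\lfloor\ep n\rfloor$. In the same way, the process has at least $k_*$ infected vertices at some time with probability at least $\vartheta_k$. Before dying out, it must then pass through a configuration with exactly $k_*$ infected vertices. From such a configuration it has at least $2k_*$ infected vertices at a time at least $1/\beta$ later, except with probability $e^{-ck_*}$. By the strong Markov property, this cycle is repeated $\lceil e^{ck_*/2}\rceil$ times with probability $1-o(1)$. This gives the lower bound on $\Text$.

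For the upper bound, in each unit time interval there is probability $((1-e^{-1})e^{-\beta})^n$ that every vertex has a recovery mark and no arrow occurs. This event ends the infection. \qed

\section{Short survival on random regular graphs}\label{sec:sub}

For $\beta<1$, Theorem \ref{thm:graph}(i) is \eqref{eq:first}. So assume $1\le\beta<\beta_c\le9/8$. Then $\chi<\infty$, and Proposition \ref{prop:value} holds with $t=\infty$. Let $G$ be a finite $d$-regular graph, with an arbitrary initial configuration having $k\ge1$ infected vertices.

\subsection{Lifting the process}
For each initially infected vertex, take a copy of $\T_d$ and a covering map to $G$ that sends the root to this vertex. Let $\mathbb F$ be the disjoint union of the copies and let $\pi:\mathbb F\to G$ be the resulting map. All kernels are taken to vanish between different copies, and $h_\infty$ is summed over the copies.

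We lift the process to $\mathbb F$. Initially the roots are infected and all other vertices are susceptible. When $x$ infects $y$ in $G$, the infected lift of $x$ infects its neighbor above $y$. Each occupied vertex of $\mathbb F$ recovers and loses immunity together with its projection. From now on $I$, $W$, $Y$ and the other quantities refer to the lifted process. The number $|I|$ is the same in $\mathbb F$ and in $G$.

For $z\in\mathbb F$, let $e_I(z)=1$ if $z$ is susceptible while $\pi(z)$ is infected, and let $e_R(z)=1$ if $z$ is susceptible while $\pi(z)$ is recovered. Otherwise these functions are $0$. Put $e=e_I+e_R$. The lifted process is thinned, with $r=-\beta e\,P\one_I$ and $r'=0$.

Choose $\gamma\in\{\frac14,\frac12\}$ with $|\alpha-\gamma|\ge\frac18$, and define
\[
Q=\frac1{1+\gamma}\sum_{j\ge0}\Big(\frac\beta{1+\gamma}\Big)^jP^j,\qquad F=Q\big(e_I+\tfrac14e_R\big).
\]
The ratio of the series is at most $9/10$. We have $Q1\le8$ and
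\begin{equation}\label{eq:Q}
\beta PQ=(1+\gamma)Q-\mathrm{Id}.
\end{equation}
Consequently $e/6\le F\le8$ and $PF\le2F$.

Let $g(y)$ be the distance from $y\in\mathbb F$ to the nearest other vertex with the same projection, and let $\omega=(9/10)^g$. The values of $g$ at neighboring vertices differ by at most $2$, so $\omega$ satisfies the hypothesis of Lemma \ref{lm:drift}(ii). We will compare the four numbers
\[
\mathsf m=\M[|I|],\qquad\mathsf a=\M[\ip e{P\one_I}],\qquad\mathsf b=\M[\ip{FW}{P\one_I}],\qquad\mathsf s=\M[\ip\omega{\one_I}].
\]
Here $\beta\mathsf a$ is the expected number of suppressed infections, $\mathsf b$ controls those suppressed in crowded places, and $\mathsf s$ measures visits to short cycles.

Since $G$ is finite, $\Text$ and the number of jumps before it have all moments. Every functional $X$ whose drift we integrate below vanishes when $I=\emptyset$. Hence all the integrals are finite and $\M[\Dr X]=-X_0$.

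Take first $X=h_\infty$ of the lifted configuration. Its drift is $-|I|-\beta\ip{e\,u_\infty}{P\one_I}$. By Proposition \ref{prop:value}, $u_\infty\ge\chi(1-CW)$, and therefore
\begin{equation}\label{eq:balance}
\mathsf m\le\chi\,(k-\beta\mathsf a+C\mathsf b).
\end{equation}
We must show that $\mathsf b$ is much smaller than $\mathsf a$, up to terms of order $k+\mathsf s$.

\subsection{Two comparison lemmas}
For $x,y\in\mathbb F$, let $Q^*(x,y)$ be the sum of $Q(x,y')$ over all $y'\ne y$ with $\pi(y')=\pi(y)$. If $Q_G$ denotes the same series for the walk on $G$, then $Q^*(x,y)=Q_G(\pi(x),\pi(y))-Q(x,y)$. So $Q^*$ is symmetric and nonnegative, and $Qe_I=Q^*\one_I$.

The first lemma says that infected vertices that come near the set $\{e=1\}$ produce suppressed infections at a comparable rate.

\begin{lemma}\label{lm:forward}
We have $\M[\ip F{\one_I}]\le C(k+\mathsf a+\mathsf b)$.
\end{lemma}

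\begin{proof}
Let $\Phi_I=\ip{Qe_I}{\one_I}=\ip{Q^*\one_I}{\one_I}$ and $\Phi_R=\ip{Qe_R}{\one_I}$. It suffices to bound $\M[\Phi_I]$ and $\M[\Phi_R]$. Put $Z=\ip{e+FW}{P\one_I}$, so that $\M[Z]=\mathsf a+\mathsf b$.

A vertex $y$ is infected at rate
\[
\nu(y)=\beta P\one_I(y)\big(1-e(y)-\one_{\{y\text{ occupied}\}}\big).
\]
Let $\bullet$ stand for $I$ or $R$. Since $e_\bullet$ vanishes on $I$, \eqref{eq:Q} gives $\beta\ip{Qe_\bullet}{P\one_I}=(1+\gamma)\Phi_\bullet$. Also $Qe_\bullet\le\min(8,4F)$, and $W\ge1$ on occupied vertices. Hence
\begin{equation}\label{eq:births}
(1+\gamma)\Phi_\bullet-CZ\le\ip{Qe_\bullet}\nu\le(1+\gamma)\Phi_\bullet.
\end{equation}

An infection at $y$ increases $\Phi_I$ by $2Qe_I(y)+Q^*(y,y)$. A recovery at $y$ decreases it by $2Qe_I(y)-Q^*(y,y)$. So \eqref{eq:births} gives $\Dr\Phi_I\ge2\gamma\Phi_I-CZ$. Integrating, we get $\M[\Phi_I]\le C(\mathsf a+\mathsf b)$.

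An infection at $y$ increases $\Phi_R$ by $Qe_R(y)$. A recovery at $y$ changes it by $-Qe_R(y)+\sum_{x\in I\setminus\{y\}}Q^*(x,y)$. Deimmunizations contribute $-\alpha\Phi_R$ to its drift. Thus
\[
(\gamma-\alpha)\Phi_R-CZ\le\Dr\Phi_R\le(\gamma-\alpha)\Phi_R+\Phi_I.
\]
If $\alpha\le\gamma-\frac18$, the left inequality gives $\M[\Phi_R]\le C(\mathsf a+\mathsf b)$. Otherwise $\alpha\ge\gamma+\frac18$. Since $\Phi_R\le8k$ initially, the right inequality then gives $\M[\Phi_R]\le8(8k+\M[\Phi_I])$.
\end{proof}

The second lemma says that only a small fraction of these encounters take place in crowded regions.

\begin{lemma}\label{lm:backward}
We have $\mathsf b\le C\big(k+\mathsf s+q\,\M[\ip F{\one_I}]\big)$.
\end{lemma}

\begin{proof}
The value $e_I(z)$ jumps to $1$ only when $\pi(z)$ is infected by the projection of a neighbor $z'$ of $z$ with $e_I(z')=1$. Hence $\Dr e_I\le\beta Pe_I-e_I$. Also $\Dr e_R\le e_I$. By \eqref{eq:Q},
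\[
\Dr F\le(\gamma+\tfrac14)Qe_I\le\tfrac34F.
\]
Let $\Psi=\ip FY$. Since $P\le J$, we have $\mathsf b\le\M[\Psi]$. Initially each copy of $\T_d$ has one occupied vertex, so \eqref{eq:J} gives $\Psi_0\le Ck$. By Lemma \ref{lm:drift}(iii) and the product rule,
\begin{equation}\label{eq:Psi}
\Dr\Psi\le-\tfrac18\Psi+Cq\ip F{\one_I}+\Gamma,
\end{equation}
where $\Gamma$ is the sum over all transitions of the rate times $\ip{\Delta F}{\Delta Y}$.

Only infections and recoveries change $Y$. Consider one at $y$, and let $z$ lie in the same copy of $\T_d$ as $y$. The other lifts of $\pi(y)$ are at distance at least $g(y)-|z-y|$ from $z$, so
\[
|\Delta F(z)|\le Q^*(z,y)\le10\,(9/10)^{g(y)-|z-y|}\le10\,\omega(y)\,2^{|z-y|}.
\]
Furthermore,
\[
|\Delta Y(z)|\le J(y,z)\big(W(z)+K(y,z)\big)+K(y,z)\,J\one_I(z).
\]
We multiply these bounds and sum over $z$. For the first term we use \eqref{eq:J} with $\zeta=2$. For the second we note that $2^{|z-y|}K(y,z)=K'(y,z)$ and use \eqref{eq:J} with $\zeta=1$, which gives $JK'\le CK'$. The result is
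\[
|\ip{\Delta F}{\Delta Y}|\le C\omega(y)(1+W'(y)).
\]
These transitions occur at $y$ at rate at most $\one_I(y)+\beta P\one_I(y)$. Hence
\[
\Gamma\le C\ip{\omega W'}{\one_I}=C\big(\Pi'_\omega+\ip\omega{\one_I}\big).
\]
Since $\Pi'_\omega$ starts at $0$, Lemma \ref{lm:drift}(ii) gives $\M[\Pi'_\omega]\le C\mathsf s$. Now integrate \eqref{eq:Psi}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:graph}(i)}
Lemmas \ref{lm:forward} and \ref{lm:backward} give $\mathsf b\le C(k+\mathsf s)+Cq(\mathsf a+\mathsf b)$. Hence $\mathsf b\le C(k+\mathsf s+q\mathsf a)$. In \eqref{eq:balance} the terms involving $\mathsf a$ now have a negative sum, and we obtain
\begin{equation}\label{eq:ms}
\mathsf m\le C\chi\,(k+\mathsf s).
\end{equation}

It remains to bound $\mathsf s$. Fix an integer $\ell$. By Lemma \ref{lm:rrg}(i), we may assume that each ball of radius $3\ell+2$ in $G=G_n$ contains at most one cycle. Let $D$ be the union of the cycles of length at most $\ell$. Define
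\[
f(x)=q^{\min(\mathrm{dist}(x,D),\,2\ell+1)}
\]
on $G$, and regard $f$ also as a function on $\mathbb F$. If $\mathrm{dist}(x,D)\le2\ell$, then at most two neighbors of $x$ are at least as close to $D$ as $x$ is, because the ball around $x$ has only one cycle. It follows that $Pf\le3qf+q^{2\ell}$ everywhere. So
\[
\Dr\ip f{\one_I}\le-\tfrac12\ip f{\one_I}+2q^{2\ell}|I|,\qquad\text{and hence}\qquad\M[\ip f{\one_I}]\le2k+4q^{2\ell}\mathsf m.
\]
If $g(y)\le\ell$, there is a non-backtracking walk of length at most $\ell$ from $\pi(y)$ to itself. Then $\pi(y)$ is within distance $\ell$ of $D$. Thus $\omega\le(9/10)^\ell+q^{-\ell}f$, and
\[
\mathsf s\le2q^{-\ell}k+\big((9/10)^\ell+4q^\ell\big)\mathsf m.
\]
Choose $\ell$ large in terms of $\chi$. Then \eqref{eq:ms} gives $\mathsf m\le c_2k$, where $c_2$ does not depend on $n$ or on the initial configuration.

Let $H(\eta)$ be the value of $\mathsf m$ for the initial configuration $\eta$ on $G_n$. Then $|I|\le H\le c_2|I|$, and $\Dr H=-|I|\le-H/c_2$. Therefore
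\[
\E|I_t|\le\E H(\eta_t)\le c_2|I_0|e^{-t/c_2}.
\]
This proves (i), and shows that $\Text\le2c_2\log n$ w.h.p. When all vertices are initially infected, $\Text$ is at least the maximum of $n$ independent exponential variables of mean one. So it is at least $\frac12\log n$ w.h.p. \qed

\section{Strong survival on Galton--Watson trees}\label{sec:strong}

Because $m<\infty$, counting downward arrow paths as in \eqref{eq:paths} shows that only finitely many vertices are infected in finite time. We will use the following consequence of the strong Markov property. Starting at a stopping time, we may replace a clock on a time interval by a fresh independent Poisson process of the same rate. As long as no two replacements overlap on the same clock, the result is still the SIRS process.

The hypothesis $\la>1/(\sqrt m-1)$ is equivalent to $m\wla^2>1$. With $p(\tau)$ as in \eqref{eq:ptau}, choose $\tau,\Delta$ large and $b>0$ small so that
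\[
m\,p(\tau)\,\wla\,e^{-b}\big(1-e^{-\alpha\Delta}\big)>1.
\]

\subsection{Returning along a path}
A \emph{return kit} of length $\ell$ consists of the following independent Poisson processes. It is \emph{good} if all the stated conditions hold.
\begin{enumerate}[(a)]
\item One process of rate $1$ on $[0,b\ell]$, required to be empty.
\item $\ell$ processes of rate $\alpha$ on $(0,\Delta]$, each required to be nonempty.
\item For $1\le i\le\ell$, a pair of processes on $[0,\infty)$ with rates $1$ and $\la$. The first point of the rate $\la$ process after time $(\Delta-bi)_+$ is required to precede all points of the rate $1$ process.
\end{enumerate}
A kit is good with probability
\[
\gamma_\ell\ge\exp\Big(-\sum_{i\ge1}(\Delta-bi)_+\Big)\Big(\wla\,e^{-b}(1-e^{-\alpha\Delta})\Big)^\ell.
\]
We fix $\ell$ so large that $\gamma_\ell\,(m\,p(\tau))^\ell>1$.

\begin{lemma}\label{lm:return}
Let $x_0,\dots,x_\ell$ be a path, and suppose that $x_\ell$ is infected at a stopping time. From that time on, a return kit can be substituted for parts of the recovery clocks of $x_1,\dots,x_\ell$, the deimmunization clocks of $x_0,\dots,x_{\ell-1}$, and the arrow clocks $x_j\to x_{j-1}$, in such a way that the following holds. If the kit is good, then $x_0$ is infected at that time or later, whatever the configuration and the other clocks are.
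\end{lemma}

\begin{proof}
Call the stopping time $0$. Use (a) as the recovery clock of $x_\ell$ on $[0,b\ell]$. Use the processes in (b) as the deimmunization clocks of $x_j$ on $(bj,bj+\Delta]$, for $0\le j<\ell$.

Say that $x_k$ \emph{scores} at time $t$ if it is infected at $t$ and $t\ge bk$. Let $s_1$ be the first time at which a vertex of the path scores, and let $k_1$ be the least index scoring then. Given $k_i\ge1$, let $s_{i+1}$ be the first time at which some $x_k$ with $k<k_i$ scores, and let $k_{i+1}$ be the least such index. From time $s_i$ on, use the $i$-th pair in (c) as the recovery clock of $x_{k_i}$ and the arrow clock $x_{k_i}\to x_{k_i-1}$. These replacements do not overlap, since $k_1=\ell$ implies $s_1\ge b\ell$.

Suppose that the kit is good. Then $s_1\le b\ell$ by (a). Assume that $s_i<\infty$ and $k_i\ge1$. We have $s_i\ge s_1\ge bk_1$ and $k_i-1\le k_1-i$. By (c), while still infected, $x_{k_i}$ sends an arrow to $y=x_{k_i-1}$ at a time
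\[
t>s_i+\Delta-bi\ge b(k_i-1)+\Delta.
\]
If $y$ has not scored before $t$, then it has not been infected since time $b(k_i-1)$. By (b) it is susceptible, so it is infected at $t$ and scores. In either case $s_{i+1}<\infty$. The indices decrease strictly, so they reach $0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:strong}}
Fix $t\ge\ell\tau$, and let $\sigma_x$ be the first infection time of $x$. Give each vertex $x$ an independent \emph{outward kit}, consisting of a rate $1$ process and one rate $\la$ process for each child. Call the edge to a child \emph{open} if the first point of its process comes before $\tau$ and before all points of the rate $1$ process. The open cluster $\mathcal C$ of the root is a Galton--Watson tree with mean $m\,p(\tau)$. Call its vertices at depths divisible by $\ell$ \emph{nodes}. The nodes form a Galton--Watson tree with mean $(m\,p(\tau))^\ell$.

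Each $x\in\mathcal C$ uses its outward kit, during $[\sigma_x,\sigma_x+\tau]$, as its recovery clock and as the arrow clocks to its children. A node continues to use the rate $1$ process until time $\sigma_x+t$. Whether $x$ belongs to $\mathcal C$ is known at time $\sigma_x$, so these replacements are legitimate. If $y\in\mathcal C$ is a child of $x$, then $\sigma_y\le\sigma_x+\tau$.

Call a node $w$ \emph{late} if it is infected at some time at least $\sigma_w+t$. Give each node $v$ an independent return kit. At the first moment at which one of its child nodes $w$ is seen to be late, apply Lemma \ref{lm:return} to the path from $v$ to $w$. By then the outward kit of $w$ has expired. So have those of the interior vertices of the path, because $\sigma_w+t\ge\sigma_v+\ell\tau$. At $v$ the return kit uses only the deimmunization clock, and different return kits use different clocks. Hence no replacements overlap.

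If $v$ has a good return kit and a late child node, then $v$ is late. Consider the nodes all of whose strict ancestor nodes have good return kits. They form a Galton--Watson tree with mean $\gamma_\ell(m\,p(\tau))^\ell>1$. It is infinite with a probability $\vartheta>0$ that does not depend on $t$.

Explore this tree breadth first. When a node is discovered, its outward kit has not been examined. So with conditional probability $e^{-t}$ its rate $1$ process has no point in $[0,t]$, in which case the node is late. If the tree is infinite, it therefore almost surely contains a late node, and then the root is late. Thus the root is infected at some time at least $t$ with probability at least $\vartheta$. Letting $t\to\infty$ completes the proof. \qed

\begin{proof}[Proof of Corollary \ref{cor:three}]
The tree $\T_d$ is a $(d-1)$-ary tree with one extra branch at the root. That branch plays no part in the proof above, so strong survival holds for $\la>1/(\sqrt{d-1}-1)$.

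For every $\la$, \eqref{eq:kernels} gives $\Dr(K\one_I)\le(2\la\sqrt d-1)K\one_I$. If $\la<1/(2\sqrt d)$, the expected total time for which the root is infected is therefore finite. Each infection lasts one unit of time on average, so the root is almost surely infected only finitely often. The remaining statements are part of Theorem \ref{thm:tree}.
\end{proof}

\end{document}
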